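# Matrix Bernstein from a nearly logarithmic seed, and spectral sparsification in small space and in NC

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a pseudorandom generator with nearly logarithmic seed length under which the matrix Bernstein inequality holds up to absolute constants. This has two consequences. Spectral sparsifiers with $O(n\log n/\varepsilon^2)$ edges can be computed in deterministic space $O(\log n\log\log n)$, which solves a problem of Doron, Murtagh, Vadhan and Zuckerman. Sparsifiers of the optimal size $O(n/\varepsilon^2)$ can be computed in deterministic NC.

## 1. Introduction

A reweighted subgraph $H$ of an $n$-vertex graph $G$ is an *$\varepsilon$-sparsifier* if the Laplacians satisfy $(1-\varepsilon)\mathcal L_G\preceq\mathcal L_H\preceq(1+\varepsilon)\mathcal L_G$. Independent edge sampling gives $O(n\log n/\varepsilon^2)$ edges [SS], and it runs in randomized logspace and in randomized NC. A deterministic but sequential algorithm gives $O(n/\varepsilon^2)$ edges [BSS]. We remove the randomness from the small-space and parallel algorithms.

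### Previous results

**Small space.** Doron, Murtagh, Vadhan and Zuckerman [DMVZ] obtain $O(n^{1+2/k}\log n/\varepsilon^2)$ edges in space $O(k\log n+\log n\log\log n)$, for polynomially bounded weights. For $O(n\log n/\varepsilon^2)$ edges they need space $\Theta(\log^2n)$. Reaching this sparsity in nearly logarithmic space is their first open problem.

**Parallel time.** Marcussen, Pyne and Rubinfeld [MPR] recently obtained $O(n\log n/\varepsilon^2)$ edges in *catalytic* logspace. They note that the problem is not known to be in NC. (The announced equality $\mathsf L=\mathsf{BPL}$ [O] concerns decision problems, whereas a sampled sparsifier depends on the coins. We do not use it.)

**Generators.** Consider a sum of $m$ matrices of dimension $d$, each determined by a symbol in $[q]$. Let $L\approx\log(d/\delta)$, where $\delta$ is the failure probability.

- Bounded independence gives Bernstein's inequality with $O(L\log(mq))$ random bits.
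- Expander walks [GLSS, R] use $\Omega(m)$ bits.
- For scalar Chernoff bounds, $O(\log(mq/\delta)(\log\log(mq/\delta))^2)$ bits suffice [GKM].
- Matrix samplers [XZ, CW] use few bits, but their guarantees ignore the variance, which sparsification needs. For domain $\{0,1\}^a$ and the optimal $O(L/\varepsilon^2)$ samples, Cheng and Wu [CW] use $a+O(L\log(L/\varepsilon))$ bits.

### New results

Logarithms are in base 2, $\|\cdot\|$ is the operator norm, and $\|\cdot\|_F$ is the Frobenius norm.

**Theorem 1.** Let $m\ge1$ and $L\ge2$ be integers and let $q$ be a power of two. There is a generator mapping a seed of
$$O(\log(mq)+L\log L)$$
bits to a string $x\in[q]^m$ with the following properties. Each $x_i$ is uniform, and is computable in time polynomial and space linear in the seed length. If $f_1,\dots,f_m$ map $[q]$ to Hermitian $d\times d$ matrices, with $\mathbb Ef_i=0$, $\|f_i\|\le R$ and $\|\sum_i\mathbb Ef_i^2\|\le\sigma^2$, then for every integer $1\le\ell\le L$,
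$$\Pr\Big[\Big\|\sum_if_i(x_i)\Big\|>13\max\{\sigma\sqrt\ell,\ R\ell\}\Big]\le4d\,2^{-\ell}.$$

**Theorem 2.** Given $0<\varepsilon<1$ and a connected $n$-vertex graph with positive integer weights at most $w_{\max}$, an $\varepsilon$-sparsifier with $O(n\log n/\varepsilon^2)$ edges can be computed in deterministic space $O(\log\nu\log\log\nu)$, where $\nu=nw_{\max}$.

**Theorem 3.** Given $0<\varepsilon<1$ and rational positive semidefinite $n\times n$ matrices $A_1,\dots,A_m$, one can compute in NC weights $s_i\ge0$, only $O(n/\varepsilon^2)$ of them nonzero, such that
$$(1-\varepsilon)\sum_iA_i\preceq\sum_is_iA_i\preceq(1+\varepsilon)\sum_iA_i.$$
In particular, $\varepsilon$-sparsifiers with $O(n/\varepsilon^2)$ edges can be computed in NC.

Theorem 1 improves the seed length above even for $d=1$. It also improves the optimal-size matrix samplers (Corollary 6).

### Method

Rao [R] proves Hoeffding's inequality for Markov chains in two moves. First, he expands a moment so that terms with an isolated factor vanish. Every surviving factor is linked to another, and each link costs a decay factor. Second, he sums the weights by an operator norm estimate, which produces the variance.

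Two moves in our proof resemble these, with two summands *linked* when a hash function puts them in the same bucket. Lemma 4 is the operator norm estimate. In Proposition 5 we build a matrix product in which isolated factors cancel exactly.

The generator repeatedly merges summands into buckets, with gradually increasing independence as in [KMN, CRSW, GKM]. Adding the matrices in a bucket would increase $R$ at every level. We instead encode the summands as unitaries and multiply them, which keeps their norms fixed.

We also borrow the recovery of a sum from a product by complex interpolation [GLSS], and the cutting of a long product after $k$ nontrivial factors [FK].

## 2. Preliminaries

A *$k$-wise independent* function has independent uniform values at any $k$ distinct inputs. If its domain and range have sizes that are powers of two and at most $N$, the standard polynomial construction uses $O(k\log N)$ bits. It can be evaluated in polynomial time and linear space.

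A function on a product set has *degree at most $k$* if it is a sum of functions of at most $k$ coordinates. Its mean is then the same under every $k$-wise independent distribution.

A random permutation of $[N]$ is *$r$-almost uniform* if the images of any $r$ distinct points are within total variation distance $N^{-r}$ of their law under a uniform permutation. This implies the same property for smaller $r$. For $N$ a power of two, such permutations can be sampled with $O(r\log N)$ bits and evaluated in time polynomial in that number [KNR].

Let $S=\sum_iX_i$ be a sum of centered $d\times d$ matrices with $\|X_i\|\le R$ and $\|\sum\mathbb EX_iX_i^*\|,\|\sum\mathbb EX_i^*X_i\|\le\sigma^2$. If every $2k$ of the $X_i$ are independent, then
$$\mathbb E\|S\|^{2k}\le5d^2\big(\sigma\sqrt{2k}+Rk\big)^{2k}.\tag{1}$$

To see this, put $a=\sigma\sqrt{2k}+Rk$. Under full independence, the matrix Bernstein inequality [T, Theorem 1.6] states that $\Pr[\|S\|\ge t]\le2d\exp\big(-\frac{t^2/2}{\sigma^2+Rt/3}\big)$. Hence $\Pr[\|S\|\ge av]\le2de^{-kv}$ for $v\ge1$. Integrating,
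$$\mathbb E\|S\|^{2k}\le\big(1+2d(2k)!/k^{2k}\big)a^{2k}\le5d\,a^{2k}.$$
Finally, $\|S\|^{2k}\le\operatorname{tr}(SS^*)^k\le d\|S\|^{2k}$, and the expected trace depends only on the $2k$-wise marginals.

## 3. A bound on monomials

If $W$ is unitary and $T=W-I$, then
$$\|T\|\le2,\qquad T^*T=TT^*=-(T+T^*).\tag{2}$$
So for sums of such matrices, the mean controls the variance.

**Lemma 4.** Let $W_1,\dots,W_N$ be independent, finitely valued random unitaries. Put $T_i=W_i-I$ and suppose $\|\sum_i\mathbb ET_i\|\le\mu$. Let $1\le r\le N/2$, let $\pi$ be an independent $r$-almost uniform permutation, and put $Y_p=T_{\pi(p)}$.

Consider a product of $s$ factors, each of the form $Y_p$ or $Y_p^*$, in which exactly $r$ distinct positions $p$ occur. Its expectation has norm at most
$$2^s\Big(\frac{2\mu+2r+2}N\Big)^r.$$

*Proof.* We use inclusion–exclusion and a row–column estimate, in the spirit of [P].

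First let $\pi$ be uniform. Take $r$ independent copies $T^{(1)},\dots,T^{(r)}$ of the family $(T_i)$. Let $F(i_1,\dots,i_r)$ be the expected product when $T^{(a)}_{i_a}$ is substituted at the $a$-th position. We must bound the average of $F$ over tuples of distinct indices.

The indicator of distinctness equals $\det(\mathbf 1[i_a=i_b])_{a,b}$. Hence
$$\sum_{i\text{ distinct}}F(i)=\sum_{\tau\in S_r}\operatorname{sgn}(\tau)F_\tau,$$
where $F_\tau$ is the sum of $F$ over tuples that are constant on the cycles of $\tau$. We claim that $\|F_\tau\|\le2^s\mu^{c(\tau)}$, where $c(\tau)$ is the number of cycles.

Give each cycle one variable, consisting of its index $i$ and the outcomes of its copies. Equip this variable with counting measure times probability measure. Then $F_\tau$ is the integral of the product over all the variables, and each factor depends on just one of them. By (2), each factor $T$ satisfies $\|\int T^*T\|=\|\int TT^*\|\le2\mu$.

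Apply the factors to a vector from right to left, and integrate out each variable at its last use. At each stage we have a vector-valued function of the variables in use. Its $L^2$ norm changes as follows.

- A variable used only once contributes $\int T$, which has norm at most $\mu$.
- The first of several uses maps $v$ to $T(\cdot)v$. This map has norm at most $\sqrt{2\mu}$.
- The last use maps $v(\cdot)$ to $\int Tv$. This is the adjoint of a map of the previous kind.
- Every other use has norm at most $2$.

This proves the claim.

Now $\sum_\tau\mu^{c(\tau)}=\mu(\mu+1)\cdots(\mu+r-1)$, and there are at least $(N/2)^r$ distinct tuples. For uniform $\pi$ we obtain the bound $2^s((2\mu+2r)/N)^r$. An almost uniform $\pi$ adds at most $2^{s+1}N^{-r}$, and $K^r+2\le(K+2)^r$ for $K\ge0$. ∎

## 4. One reduction step

A *system of size $N$* is a family $\mathcal W$ of maps $W_1,\dots,W_N$ from $[N]$ to the $d\times d$ unitaries. For $x\in[N]^N$ put
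$$S_{\mathcal W}(x)=\sum_i(W_i(x_i)-I),\qquad\mu(\mathcal W)=\|\mathbb E_xS_{\mathcal W}(x)\|,$$
where the expectation is over uniform $x$.

Fix integers $3\le\ell\le L$ with $\eta:=d2^{-\ell}\le1$. Let $\rho\ge\max\{64,L\}$ be a power of two, and set
$$M=\rho^{100},\qquad N=M^2,\qquad k=500+\lceil L/\log\rho\rceil\le9\rho.$$

A *step* consists of three independent random objects:

- a $2k$-wise independent function $h:[N]\to[M]$;
- a $2k$-wise independent function $\phi:[N]\times[M]\to[N]$;
- a $2k$-almost uniform permutation $\pi$ of $[N]$.

A step expands a string $y\in[M]^M$ to the string $x(y)\in[N]^N$ given by
$$x(y)_i=\phi(i,y_{h(i)}).$$
It also turns a system $\mathcal W$ of size $N$ into a system $\mathcal W'$ of size $M$:
$$W'_b(z)=\prod_{p:\ h(\pi(p))=b}W_{\pi(p)}\big(\phi(\pi(p),z)\big),$$
with the factors in increasing order of $p$.

**Proposition 5.** Suppose $\mu(\mathcal W)\le3\ell$. There are nonnegative quantities $\Phi(y)$ and $\Theta$, determined by $\mathcal W$ and the step, such that always
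$$\|S_{\mathcal W'}(y)-S_{\mathcal W}(x(y))\|\le\frac\ell{\log\rho}+\Phi(y),\tag{3}$$
$$\mu(\mathcal W')\le\mu(\mathcal W)+\frac\ell{\log\rho}+\frac1\rho+\Theta.\tag{4}$$
Over the random step, $\mathbb E\Phi(y)\le\eta\rho^{-9}$ for each fixed $y$, and $\mathbb E\Theta\le2\eta\rho^{-9}$. For a fixed step, $\Phi$ has degree at most $2k$ in $y$.

*Proof.* Fix $y$ and write $x=x(y)$. The pairs $(h(i),x_i)$ are $2k$-wise independent. Put
$$Y_p=W_{\pi(p)}(x_{\pi(p)})-I,\qquad g_p=h(\pi(p)),\qquad U_b=\prod_{p:\,g_p=b}(I+Y_p).$$
We call $g_p$ the *bucket* of position $p$. The matrix in (3) is
$$\Delta=\sum_b(U_b-I)-\sum_pY_p.$$

**Part 1: $\Delta$ as a derivative.** Write $\mathcal D(A)=\begin{pmatrix}0&A\\A^*&0\end{pmatrix}$. For unitary $U$, the matrix $P_U=(I+\mathcal D(U))/2$ is an orthogonal projection. For a projection $Q$ and complex $w\ne0$, write $w^{\pm Q}=I+(w^{\pm1}-1)Q$. Put $P=P_I$ and $E_w(U)=w^{P_U}w^{-P}$, and define
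$$\Pi(w)=\prod_{b=1}^M\Big(E_w(U_b)\prod_{p:\,g_p=b}E_w(I+Y_p)^{-1}\Big).$$
This Laurent polynomial is unitary for $|w|=1$. It satisfies $\Pi(1)=I$ and $\Pi'(1)=\mathcal D(\Delta)/2$.

Let $A=\max_{|w|=\rho}\|\Pi(w)\|$, and let $v$ be a unit eigenvector of $\mathcal D(\Delta)$ with eigenvalue $\|\Delta\|$. Hadamard's three-circle theorem gives $|v^*\Pi(w)v|\le w^{\log A/\log\rho}$ for real $w\in[1,\rho]$. Equality holds at $w=1$. Comparing derivatives there,
$$\|\Delta\|\le\frac{\log A^2}{\log\rho}.\tag{5}$$

**Part 2: isolated factors cancel.** With $\hat U=\operatorname{diag}(U,I)$ we have $P_U=\hat UP\hat U^*$. Therefore
$$E_w(U)=\hat U\cdot w^P\hat U^*w^{-P},\qquad E_w(U)^{-1}=I+\tfrac{w^{-1}-1}2\,w^P\mathcal D(U-I).$$

A *slot* is a triple $\lambda=(b,a,p)\in[M]\times[3]\times[N]$. Order the slots by $b$, then by $a$, then by $p$, with $p$ decreasing when $a=2$ and increasing otherwise. Then $\Pi=\prod_\lambda(I+Z_\lambda)$, where $Z_{b,a,p}=0$ if $g_p\ne b$, and otherwise
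$$Z_{b,1,p}=\operatorname{diag}(Y_p,0),\qquad Z_{b,2,p}=w^P\operatorname{diag}(Y_p^*,0)\,w^{-P},\qquad Z_{b,3,p}=\tfrac{w^{-1}-1}2\,w^P\mathcal D(Y_p).$$
In every case
$$Z_{b,a,p}=\mathbf 1[g_p=b]\,\big(C_a(w)\otimes Y_p+C'_a(w)\otimes Y_p^*\big).\tag{6}$$
The $2\times2$ matrices $C_a,C'_a$ are deterministic, involve only the powers $w^{-1},1,w$, and have norm at most $\rho$ on $|w|=\rho$.

For a set $\mathcal S$ of slots, let $Z_{\mathcal S}$ be the ordered product of the $Z_\lambda$ with $\lambda\in\mathcal S$. Call a bucket *lonely* in $\mathcal S$ if it occurs in $\mathcal S$ with exactly one position. Call $\mathcal S$ *linked* if it has no lonely bucket.

By construction,
$$(I+Z_{b,1,p})(I+Z_{b,2,p})(I+Z_{b,3,p})=I.$$
So, in the expansion of the $b$-th factor of $\Pi$, the terms that use only position $p$ sum to zero. Hence
$$\Pi=\sum_{\mathcal S\text{ linked}}Z_{\mathcal S}.\tag{7}$$

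**Part 3: short sums are small.** Let $1\le s\le k$. Let $\mathcal F$ be a fixed family of $s$-element sets of slots, each with at most $t$ lonely buckets. Write
$$Z_{\mathcal F}=\sum_{\mathcal S\in\mathcal F}Z_{\mathcal S}=\sum_{|j|\le s}F_jw^j,\qquad\langle Z_{\mathcal F}\rangle=3^s\sum_j\rho^{2j}\|F_j\|_F^2.$$
By Cauchy–Schwarz, $\|Z_{\mathcal F}(w)\|_F^2\le\langle Z_{\mathcal F}\rangle$ on $|w|=\rho$. We claim that
$$\mathbb E\langle Z_{\mathcal F}\rangle\le d\,M^t\rho^{-10s}.\tag{8}$$

Fix $w$ with $|w|=\rho$ and expand
$$\mathbb E\|Z_{\mathcal F}(w)\|_F^2=\sum_{\mathcal S,\mathcal S'\in\mathcal F}\mathbb E\operatorname{tr}Z_{\mathcal S}Z_{\mathcal S'}^*.$$
Given $\pi$, each term involves at most $2k$ of the pairs $(h(i),x_i)$. We may therefore treat these pairs as fully independent.

A term vanishes unless each position in $\mathcal S\cup\mathcal S'$ occurs with only one bucket. In that case the number $r$ of positions satisfies $s/3\le r\le2s$. Since $2\mu(\mathcal W)+2r+2\le\rho^2$, Lemma 4 and (6) bound the absolute value of the term by
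$$2d\,(4\rho)^{2s}M^{-r}(\rho^2/N)^r.$$

The union $\mathcal S\cup\mathcal S'$ has at most $2t$ lonely buckets, so it uses at most $r/2+t$ buckets. To count the pairs $(\mathcal S,\mathcal S')$ with a given $r$, choose:

- the positions, in $\binom Nr$ ways;
- their partition into buckets, in at most $r!$ ways;
- the names of the buckets, in at most $M^{r/2+t}$ ways;
- the slots of each position that lie in $\mathcal S$ and in $\mathcal S'$, in at most $64^r$ ways.

As $64\rho^2/\sqrt M\le\rho^{-47}$, we get
$$\mathbb E\|Z_{\mathcal F}(w)\|_F^2\le2dM^t(4\rho)^{2s}\sum_{r\ge s/3}\Big(\frac{64\rho^2}{\sqrt M}\Big)^r\le4dM^t(16\rho^{-13})^s.$$
Averaging over the circle and using Parseval's identity gives (8).

**Part 4: long sums factor into short ones.** Linked sets are recognized by a deterministic automaton that reads slots in increasing order. It has a start state $o$ and states $(\lambda,e)$ with $e\in\{0,1\}$. Here $\lambda$ is the last slot read, and $e=1$ means that two distinct positions have been read in its bucket. The automaton may leave a bucket only when $e=1$. The states with $e=1$ accept. There are $V=6NM+1\le7M^3$ states.

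Let $\mathbf Z$ be the block matrix indexed by states whose block is $Z_\lambda$ for a transition reading $\lambda$, and zero where there is no transition. It is nilpotent. By (7),
$$\Pi=I+\sum_{s\ge1}H_s,\qquad H_s=\sum_{u\text{ accepting}}(\mathbf Z^s)_{o,u}.$$
Each $H_s$ is a sum $Z_{\mathcal F}$ with $t=0$. Each block of $\mathbf Z^s$ is such a sum with $t=2$, because only the first and last buckets of a path can be lonely.

Put $\Lambda=2^\ell M^6$ and define
$$\alpha=\sum_{s=1}^k\rho^{8s}\sum_{u,u'}\langle(\mathbf Z^s)_{u,u'}\rangle,\qquad\beta=\sum_{s=1}^k2^s\langle H_s\rangle,\qquad\Phi(y)=\frac{4N\alpha}{\Lambda^2}+\frac\beta{2^\ell}.\tag{9}$$
By (8), $\mathbb E\alpha\le dM^9$ and $\mathbb E\beta\le3d\rho^{-10}$. Hence $\mathbb E\Phi(y)\le\eta\rho^{-9}$. For a fixed step, $Z_{b,a,p}$ depends on $y$ only through $y_b$, so $\Phi$ has degree at most $2k$.

If $\alpha>\Lambda^2$, then (3) holds because $\|\Delta\|\le4N$.

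Otherwise, on $|w|=\rho$ we have $\|\mathbf Z^s\|\le\Lambda\rho^{-4s}$ for $1\le s\le k$. Our choice of $k$ gives $\rho^{4k}\ge\Lambda^3$, so $\|\mathbf Z^k\|\le\Lambda^{-2}$. Therefore
$$\sum_{s>k}\|H_s\|\le V\sum_{j\ge1}\Lambda^{-2j}\sum_{s=1}^k\Lambda\rho^{-4s}\le1.$$
Also $\sum_{s\le k}\|H_s\|\le\sqrt\beta$ by Cauchy–Schwarz. So $A\le2+\sqrt\beta$, and $A^2\le8+2\beta\le2^\ell+2\beta$. Now (5) gives
$$\|\Delta\|\le\frac{\ell+3\cdot2^{-\ell}\beta}{\log\rho},$$
which implies (3).

**Part 5: the new mean.** The mean of $S_{\mathcal W'}$ equals its average over the $M$ constant strings $(z,\dots,z)$. Applying (3) to these strings,
$$\mu(\mathcal W')\le\mu(\mathcal W)+\frac\ell{\log\rho}+\frac1M\sum_z\Phi(z,\dots,z)+\|\Gamma\|,$$
where
$$\Gamma=\frac1M\sum_{i,z}\big(W_i(\phi(i,z))-\mathbb EW_i\big).$$
By (2), inequality (1) applies to $\Gamma$ with $R=2/M$ and $\sigma^2=6\ell/M$. For these values $\sigma\sqrt{2k}+Rk\le\rho^{-40}$. Since $d\le2^\ell\le\rho^k$,
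$$\mathbb E(\rho\|\Gamma\|)^{2k}\le5d^2\rho^{-78k}\le\eta\rho^{-9}.$$
Finally, $\|\Gamma\|\le1/\rho+(\rho\|\Gamma\|)^{2k}$. So (4) holds with $\Theta=\frac1M\sum_z\Phi(z,\dots,z)+(\rho\|\Gamma\|)^{2k}$. ∎

## 5. The generator

**Construction.** Let $\rho_J$ be the least power of two that is at least $\max\{64,L\}$. Put
$$\rho_{j-1}=\rho_j^2,\qquad N_j=\rho_j^{100},\qquad k_j=500+\lceil L/\log\rho_j\rceil,$$
where $J\ge0$ is the least integer that makes $N_0\ge\max\{m,q\}$.

Choose independent steps $1,\dots,J$, where step $j$ has parameter $\rho_j$. Independently, choose a $2L$-wise independent string $x^{(J)}\in[N_J]^{N_J}$. For $j=J,\dots,1$, let step $j$ expand $x^{(j)}$ to $x^{(j-1)}$. Output the first $m$ symbols of $x^{(0)}$, reduced modulo $q$. The permutations do not affect the output.

**Proof of Theorem 1.** Step $j$ uses $O(k_j\log\rho_j)=O(L+\log\rho_j)$ bits. At most $\log L$ steps have $\log\rho_j\le L$. The costs of the other steps form a geometric series with sum $O(\log\rho_0)=O(\log(mqL))$. The string $x^{(J)}$ uses $O(L\log L)$ bits. This gives the seed length. Each output symbol is uniform, and is obtained by evaluating each of the functions once.

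For the tail bound we may assume $\eta=d2^{-\ell}<1/4$, so that $\ell\ge3$. Put $\tau=\max\{R,\sigma/\sqrt\ell\}$. Define a system $\mathcal W_0$ of size $N_0$ by
$$W_i=\sqrt{I-f_i^2/\tau^2}+\mathrm i\,f_i/\tau\quad(i\le m),\qquad W_i=I\quad(i>m),$$
reading arguments modulo $q$. Since $0\le1-\sqrt{1-u^2}\le u^2$ on $[-1,1]$, we have $\mu(\mathcal W_0)\le\sigma^2/\tau^2\le\ell$.

Let step $j$ turn $\mathcal W_{j-1}$ into $\mathcal W_j$. Write $\mu_j=\mu(\mathcal W_j)$ and $S_j=S_{\mathcal W_j}(x^{(j)})$. Step $j$ is independent of the pair $(\mathcal W_{j-1},x^{(j)})$. By Proposition 5 and Markov's inequality, the event
$$\mu_{j-1}\le2\ell\quad\text{and}\quad\Phi_j(x^{(j)})+\Theta_j>1/\rho_j$$
has probability at most $3\eta\rho_j^{-8}$. These probabilities sum to at most $\eta$.

Suppose none of these events occurs. We have
$$\sum_{j=1}^J\Big(\frac\ell{\log\rho_j}+\frac2{\rho_j}\Big)\le\ell.\tag{10}$$
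Induction with (3) and (4) then gives $\mu_j\le2\ell$ for all $j$, and $\|S_0-S_J\|\le\ell$.

Next condition on any steps for which $\mu_J\le2\ell$. By (2), we may apply (1) to $S_J-\mathbb ES_J$ with $k=\ell$, $R=2$ and $\sigma^2=4\ell$. Thus $\|S_J-\mathbb ES_J\|\le10\ell$, except with probability at most $5d^24^{-\ell}\le2\eta$.

So $\|S_0\|\le13\ell$ with probability at least $1-3\eta$. The theorem follows because $\sum_if_i(x_i)=\tau(S_0-S_0^*)/(2\mathrm i)$. ∎

**Corollary 6.** Let $0<\varepsilon,\delta<1$ and $L=\lceil\log(16d/\delta)\rceil$. Using $a+O(\log(1/\varepsilon)+L\log L)$ bits, one can efficiently sample $t=O(L/\varepsilon^2)$ points $z_i\in\{0,1\}^a$ with the following property. For any $f_i:\{0,1\}^a\to\mathbb C^{d\times d}$ with $\|f_i\|\le1$, we have $\|\frac1t\sum_i(f_i(z_i)-\mathbb Ef_i)\|\le\varepsilon$ with probability at least $1-\delta$.

*Proof.* Take an explicit expander on $\{0,1\}^a$ with second singular value $\lambda\le\varepsilon\sqrt{\delta/(8d)}$ and degree $q=\operatorname{poly}(1/\lambda)$, a power of two. Pick a uniform vertex.

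The average of $\frac1t\sum_if_i$ over its neighbours has mean squared Frobenius error at most $\lambda^2d$. So this error exceeds $\varepsilon/2$ with probability at most $\delta/2$.

Now choose $t$ neighbours with the generator. Apply Theorem 1 to the functions $\mathcal D(f_i)$, centered on the neighbourhood, with $R=2$, $\sigma^2=t$ and $\ell=L$. ∎

## 6. Nearly logarithmic space

We follow the sample-and-test scheme of [DMVZ]. We use the following result [MRSV, Theorem 3.1]. For a connected multigraph of input length $\nu$ with Laplacian $\mathcal L$, a matrix lying between $e^{-\gamma}\mathcal L^+$ and $e^\gamma\mathcal L^+$ can be computed in deterministic space $O(\log\nu\log\log(\nu/\gamma))$. Here $\mathcal L^+$ is the pseudoinverse.

**Proof of Theorem 2.** If $\varepsilon<1/n$, output $G$. Otherwise round $\varepsilon$ down to a power of two.

The nonzero eigenvalues of $\mathcal L=\mathcal L_G$ lie in $[n^{-2},2\nu]$. View $G$ as a multigraph and apply the cited result with $\gamma=\nu^{-O(1)}$. Round the entries to $O(\log\nu)$ bits and add a small multiple of $I$. This gives a symmetric $Z$ with $\mathcal L^+\preceq Z\preceq\mathcal L^++I/(2\nu)$. In particular,
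$$\mathcal L^+\preceq Z\preceq2\mathcal L^+\quad\text{as quadratic forms on }\mathbf 1^\perp.\tag{11}$$

*Sampling.* For an edge $e$ with weight $w_e$ and signed incidence vector $b_e$, put
$$A_e=w_e\mathcal L^{+/2}b_eb_e^{\mathsf T}\mathcal L^{+/2},\qquad\tau_e=w_eb_e^{\mathsf T}Zb_e.$$
Then $\sum_eA_e\preceq I$, $\|A_e\|\le\tau_e$ and $\sum_e\tau_e\le2n$.

Let $L=\ell=\lceil\log(16n)\rceil$ and $K=52^2\ell/\varepsilon^2$. Let $p_e$ be $\min\{1,K\tau_e+n^{-2}\}$, rounded up to a power of two. Then $\sum_ep_e\le5Kn$.

Run the generator with $q$ the least power of two that is at least $n^2$. Put $e$ in $H$, with weight $w_e/p_e$, if $x_e\le qp_e$.

The functions $f_e(z)=(\mathbf 1[z\le qp_e]/p_e-1)A_e$ vanish when $p_e=1$. They satisfy the hypotheses of Theorem 1 with $R=\sigma^2=1/K$. So with probability at least $3/4$,
$$\operatorname{err}(H):=\|\mathcal L^{+/2}(\mathcal L_H-\mathcal L)\mathcal L^{+/2}\|\le\varepsilon/4.$$
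By Markov's inequality, $H$ has at most $10Kn$ edges with probability at least $1/2$. Hence some seed achieves both.

*Testing.* Let $t$ be the least power of two that is at least $\max\{2,\log n\}$. By (11),
$$\operatorname{err}(H)^t\le\operatorname{tr}\big[(Z(\mathcal L_H-\mathcal L))^t\big]\le n\,(2\operatorname{err}(H))^t.$$
Enumerate the seeds, and output the first $H$ that has at most $10Kn$ edges and trace at most $\varepsilon^t$. The seed found above passes this test. Any $H$ that passes is an $\varepsilon$-sparsifier.

*Space.* A seed has $O(\log n\log\log n)$ bits. The trace is computed exactly by $O(\log\log n)$ matrix squarings, on numbers with $O(t\log\nu)$ bits. Each squaring takes space $O(\log\nu)$. Composition of space-bounded algorithms gives the stated bound. ∎

## 7. Optimal sparsifiers in NC

All arithmetic in this section is exact, over $\mathbb Q$ or $\mathbb Q(\mathrm i)$. We use the standard facts that iterated matrix products, inverses and ranks are computable in NC.

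### 7.1 Finding signs

The generator has slightly more than polynomially many seeds. However, each step has only polynomially many choices, and the low degree of $\Phi$ lets us fix the steps one at a time.

**Lemma 7.** Let $B_1,\dots,B_m$ be rational symmetric $d\times d$ matrices with $\sum_iB_i^2\preceq I$. Let $Q$ be a rational positive semidefinite quadratic form on $\mathbb R^m$, with mean $\mathbb EQ$ over uniform signs. In NC one can find $\xi\in\{\pm1\}^m$ with
$$\Big\|\sum_i\xi_iB_i\Big\|=O(\log^{100}(2md)),\qquad Q(\xi)\le3\,\mathbb EQ.$$

*Proof.* Use the parameters of Section 5 with $q=2$ and $L=\ell=\lceil\log(8md)\rceil$. Write $\xi_i=(-1)^{x_i}$. Define $\mathcal W_0$, padded with identities, by
$$W_i(x_i)=(I+\mathrm i\xi_iB_i)(I-\mathrm i\xi_iB_i)^{-1}=I+2\mathrm i\xi_iB_i-2B_i(I-\mathrm i\xi_iB_i)^{-1}B_i.$$
The inverses are contractions and $\sum B_i^2\preceq I$. Hence
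$$\Big\|S_{\mathcal W_0}(x)-2\mathrm i\sum_i\xi_iB_i\Big\|\le2.\tag{12}$$
In particular $\mu_0\le2$.

Let $\Psi_0(x)=\ell\,Q(\xi)/\mathbb EQ$, or $\Psi_0=0$ if $Q=0$. Once step $j$ is fixed, put
$$\Psi_j(y)=\Psi_{j-1}(x(y))+\Phi_j(y).$$
Each coordinate of $x(y)$ depends on one coordinate of $y$, and $k_j$ is nondecreasing in $j$. So $\Psi_j$ is nonnegative and has degree at most $2k_j$. Let $\bar\Psi_j$ be its mean over uniform $y$.

For $j=1,\dots,J$ in turn, choose step $j$ to minimize $\mu_j+\bar\Psi_j$. For a random step and fixed $y$, the string $x(y)$ is $2k_j$-wise independent, so $\Psi_{j-1}(x(y))$ has mean $\bar\Psi_{j-1}$. If $\mu_{j-1}\le3\ell$, Proposition 5 therefore shows that the minimizer satisfies
$$\mu_j+\bar\Psi_j\le\mu_{j-1}+\bar\Psi_{j-1}+\frac\ell{\log\rho_j}+\frac2{\rho_j}.$$
By (10) and induction, $\mu_j+\bar\Psi_j\le3\ell$ for all $j$.

Finally, search a $2k_J$-wise independent sample space for a string $x^{(J)}$ with $\Psi_J(x^{(J)})\le3\ell$, and expand it to $x^{(0)}$. Then $Q(\xi)\le3\mathbb EQ$. By (3),
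$$\|S_0\|\le\|S_J\|+4\ell\le2N_J+4\ell=O(L^{100}).$$
Together with (12), this gives the norm bound.

It remains to check the complexity. Step $j$ has $2^{O(k_j\log\rho_j)}=\operatorname{poly}(md)$ choices. The mean $\bar\Psi_j$ is an average over a $2k_j$-wise independent sample space, also of polynomial size. Each matrix in $\mathcal W_j$ is a product of at most $m$ of the original unitaries, so it has polynomial bit length.

By (9), $\Phi_j(y)$ is computed from the first $k_j$ powers of a polynomial-size matrix of Laurent polynomials. The norm $\mu_j$ need only be computed to within $1/(4\rho_j)$, because the displayed recurrence has slack at least $1/(2\rho_j)$. Traces of polynomially large powers give this accuracy. Thus each of the $O(\log\log(4m))$ rounds is in NC. ∎

### 7.2 Partial colouring in polylogarithmically many steps

We use the partial colouring approach of Reis and Rothvoss [RR]; see [LWZ] for a sequential deterministic version. Our potential is a truncation of the barrier of Lee and Sun [LS].

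**Lemma 8.** Let $A_1,\dots,A_m\succeq0$ be rational $n\times n$ matrices with $\sum_iA_i\preceq I$. Suppose $m\ge n$ and $m$ exceeds a suitable absolute constant. In NC one can find $x\in[-1,1]^m$, with at least $m/4$ coordinates equal to $-1$, such that
$$\Big\|\sum_ix_iA_i\Big\|\le8000\sqrt{n/m}.$$
The coordinates of $x$ have $O(\log\log m)$ bits.

*Proof.* Let $\sigma$ be a power of two in $[\sqrt{n/m},\,2\sqrt{n/m})$. Put $B_i=\operatorname{diag}(A_i,-A_i)/\sigma$, so that $\sum_i|B_i|\preceq I/\sigma$. With $t=\lceil\log(4n)\rceil$, define
$$p(z)=\sum_{j=1}^t\frac{z^j}{j!},\qquad\psi(z)=z^2p'(z),\qquad\chi(z)=z+z^2.$$
We maintain a vector $x$ and a number $u$ such that
$$G=\Big(uI-\sum_ix_iB_i\Big)^{-1}\succ0,\qquad\operatorname{tr}p(G)\le4n.\tag{13}$$
This holds at the start, when $x=0$ and $u=1$. It implies $\|G\|\le(4n\,t!)^{1/t}\le2t$ and $\operatorname{tr}\chi(G)\le8n$. Write $\gamma=\operatorname{tr}\psi(G)$.

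*Taylor expansion.* Let $E$ be symmetric with $\|E\|\le1/(4t^2)$. Then $G^{-1}-E\succ0$, and the Neumann series gives
$$\operatorname{tr}p\big((G^{-1}-E)^{-1}\big)=\operatorname{tr}p(G)+\sum_{r\ge1}D_r(E,\dots,E).$$
Here $D_r$ is multilinear and $D_1(E)=\operatorname{tr}(\psi(G)E)$.

The $j$-th power contributes $\binom{j+r-1}r\le jt^{r-1}$ traces to $D_r$. By Hölder's inequality, each is at most $\operatorname{tr}(G^{j+r})\prod_a\|E_a\|$ in absolute value. Since $\gamma=\sum_j(j/j!)\operatorname{tr}G^{j+1}$,
$$|D_r(E_1,\dots,E_r)|\le(2t^2)^{r-1}\gamma\prod_a\|E_a\|.\tag{14}$$

We need a sharper bound for $r=2$. In an eigenbasis of $G$, with eigenvalues $g_a$, the usual second-derivative formula for trace functions reads
$$D_2(E,E)=\frac12\sum_{a,b}g_ag_b\,\frac{\psi(g_a)-\psi(g_b)}{g_a-g_b}\,E_{ab}^2,$$
where the quotient means $\psi'(g_a)$ if $g_a=g_b$. For $g\ge h>0$ we have
$$gh\,\frac{\psi(g)-\psi(h)}{g-h}\le2\psi(g)\chi(h).$$
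Indeed, if $h\le g/2$, the left side is at most $2h\psi(g)$. If $h>g/2$, convexity of $\psi$ and $p''\le p'$ bound it by $gh\psi'(g)\le(2h+gh)\psi(g)$. It follows that
$$D_2(E,E)\le2\operatorname{tr}\big(\psi(G)E\chi(G)E\big).\tag{15}$$

*One move.* Suppose at least $m/2$ coordinates have $|x_i|<1$. Let $\mathcal I$ be the set of those that also satisfy
$$\operatorname{tr}\big((I+\chi(G))|B_i|\big)\le40\sigma.$$
These traces sum to at most $10n/\sigma\le10\sigma m$ over all $i$. Hence $|\mathcal I|\ge m/4$. Moreover, $\sum_{i\in\mathcal I}B_i^2\preceq40I$.

For signs $\xi$ on $\mathcal I$, extended by zero, put
$$Y=\sum_i\xi_iB_i,\qquad Q_0(\xi)=2\operatorname{tr}\big(\psi(G)Y\chi(G)Y\big).$$
The form $Q_0$ is positive semidefinite. Since $G$ is block diagonal,
$$\mathbb EQ_0=2\sum_{i\in\mathcal I}\operatorname{tr}\big(\psi(G)|B_i|\chi(G)|B_i|\big)\le2\sum_{i\in\mathcal I}\operatorname{tr}\big(\psi(G)|B_i|\big)\operatorname{tr}\big(\chi(G)|B_i|\big)\le80\gamma.$$

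Apply Lemma 7 to the matrices $B_i/7$, $i\in\mathcal I$, and the form $Q_0(\xi)/(80\gamma)+\langle x,\xi\rangle^2/m$. This form has mean at most $2$. We obtain signs with
$$\|Y\|\le\kappa,\qquad Q_0(\xi)\le480\gamma,\qquad\langle x,\xi\rangle^2\le6m,$$
where $\kappa=\Theta(\log^{100}m)$ is fixed in advance. Negating $\xi$ if necessary, assume $D_1(Y)\le0$.

Replace $x$ by $x+\theta\xi$ and $u$ by $u+481\theta^2$. Here $1/\theta=\Theta(t^4\kappa^3)$ is a fixed integer with a sufficiently large implied constant. This move corresponds to $E=\theta Y-481\theta^2I$. By (14) and (15), the potential changes by at most
$$\big(-481\theta^2+480\theta^2+O(\theta^3t^4\kappa^3)\big)\gamma\le0.$$
So (13) is preserved. The coordinates of $x$ stay in $[-1,1]\cap\theta\mathbb Z$.

*Termination.* Each move increases $\|x\|_2^2$ by at least $\theta^2m/4-2\theta\sqrt{6m}$. For large $m$ this is at least $\theta^2m/8$. So after at most $8/\theta^2=\operatorname{polylog}(m)$ moves, more than $m/2$ coordinates equal $\pm1$.

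At that point $u\le1+8\cdot481<4000$, and (13) gives $\|\sum_ix_iA_i\|\le4000\sigma$. One of $x$ and $-x$ is the required vector. Each move is computable in NC. ∎

**Proof of Theorem 3.** Let $\Sigma=\sum_iA_i$. Every $A_i$ annihilates $\ker\Sigma$. By restricting to the coordinates of a maximal independent set of columns of $\Sigma$, we may assume $\Sigma\succ0$.

Take the last column of the inverse of each leading principal block of $\Sigma$, padded with zeros. These vectors form a $\Sigma$-orthogonal basis. After rescaling them by powers of two and changing basis, we may assume $I/4\preceq\Sigma\preceq I$. These operations are in NC.

Start with all $s_i=1$, and let $m'$ denote the current number of nonzero weights. While $m'>Cn/\varepsilon^2$, apply Lemma 8 to the $m'$ matrices $s_iA_i/2$, and replace $s_i$ by $s_i(1+x_i)$.

Each round removes at least a quarter of the support. It changes $\sum_is_iA_i$ by at most $16000\sqrt{n/m'}$ in norm. These errors are dominated by a geometric series, whose sum is at most $\varepsilon/4$ when the constant $C$ is large. In particular $\sum_is_iA_i\preceq2I$ throughout, so Lemma 8 always applies.

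There are $O(\log m)$ rounds. At the end, $\|\sum_is_iA_i-\Sigma\|\le\varepsilon/4$. Since $\Sigma\succeq I/4$, the theorem follows. ∎

## 8. Limitations

We have not optimized constants or exponents, and the NC algorithm is not work-efficient. We do not obtain the optimal seed length $O(\log(mq)+L)$. Nor do we place sparsification in $\mathsf L$ or $\mathsf{SC}$, or reach $O(n/\varepsilon^2)$ edges in nearly logarithmic space.
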